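\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,fullpage}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\e}{\varepsilon}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\makeatletter
\renewcommand{\subsection}{\@startsection{subsection}{2}{0mm}{-\baselineskip}{-0.5em}{\normalfont\bfseries\itshape}}
\renewcommand{\section}{\@startsection{section}{1}{0mm}{-2\baselineskip}{\baselineskip}{\normalfont\large\scshape\centering}}
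\makeatother

\title{Hessians of mean-field glasses:\\ Delocalization and universality at the ground state}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $V$ be an arbitrary smooth confining function on $\R^N$, on the sphere, or on a more general $N$-dimensional submanifold, and let $J$ be drawn from the Gaussian orthogonal ensemble (GOE). We study the Hessian of $V(x)+\frac12\langle x,Jx\rangle$ at its global minimum, or at a sample of its Gibbs measure. Uniformly in $V$ and in the temperature, the following holds in the bulk of the spectrum, for any $\e>0$.
\begin{enumerate}[(i)]
\item The density of states is a free convolution with the semicircle law, down to the scale $N^{-1+\e}$.
\item The local eigenvalue statistics are those of the GOE at every energy outside a set of Lebesgue measure $N^{-1+\e}$.
\item Apart from a polynomially small proportion, the normalized eigenvectors have all their entries bounded by $N^{-1/2+\e}$.
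\end{enumerate}
Examples include the soft-spin Sherrington--Kirkpatrick model and all mixed spherical spin glasses with a two-spin term, whatever their type of replica symmetry breaking.

The proof rests on two observations. (1) Given the configuration and its local fields, the remaining disorder has a density which is monotone for the order of symmetric matrices. (2) Such a law is the endpoint of a matrix Brownian motion with a positive semidefinite drift, and here the trace of this drift is of order one.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Random matrices selected by an optimization problem.}
The harmonic vibrations of a glass are described by the Hessian of its energy. In the simplest mean-field model the energy is $\sum_i v(x_i)+\frac12\langle x,Jx\rangle$, with $J$ a GOE matrix, and the Hessian at the ground state $x_*$ is
\begin{equation}\label{e:soft}
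H={\rm diag}\big(v''(x_{*,i})\big)+J .
\end{equation}
If the diagonal were independent of $J$, this would be a deformed GOE matrix, whose local statistics are well understood \cite{LSSY,LSY}. But $x_*$ solves a nonconvex optimization problem whose data is $J$. In the physics literature it is customary to disregard this dependence in the bulk of the spectrum, see for example \cite{BM,BLRUZ}. GOE level statistics have been observed numerically for Hessians of liquids \cite{SDF}, of amorphous clusters \cite{SMP} and of neural networks \cite{BGK}, and local random matrix behavior of Hessians is a working hypothesis in \cite{BKMNG}. The problem considered here is to prove it for the true ground state of a glassy mean-field model.

The rigorous results we know come from two methods.
\begin{enumerate}[(i)]
\item The Kac--Rice formula gives the law of the Hessian under the annealed measure on critical points \cite{Fyo,ABC,AB}. This measure describes the ground state when the first moment is sharp, as for pure spherical models \cite{Sub17,SZ} or in a strong external field \cite{BCNS}. For general mixtures the first moment does not even locate the ground state energy.
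\item Large deviations of the empirical spectral measure occur at speed $N^2$, which allows a union bound over all configurations. This gives the macroscopic spectrum of the Hessian with no assumption on the phase \cite{Sub21}. For spherical models, the position of its lower edge at near ground states is studied in \cite{Sel}.
\end{enumerate}
The second method has to pay a factor $e^{CN}$, which is also the cost of changing the distribution of all eigenvalue gaps. It therefore gives no access to local statistics. To our knowledge, neither these statistics nor the sup norm of the eigenvectors were known in a phase where the first method fails.

\subsection{Monotonicity and Dyson Brownian motion with a drift.}
We do not try to find $x_*$. We condition on $x_*$ and $Jx_*$, and look at the compression $W$ of $J$ to the hyperplane $x_*^\perp$. Adding a positive semidefinite matrix to $W$ leaves the energy of $x_*$ unchanged and raises that of every competitor. Hence the conditional law of $W$, although it may be exponentially far from the GOE, has a \emph{monotone} density with respect to it.

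Following F\"ollmer \cite{Fol}, see also \cite{Leh,Eld}, we realize this law as the value at time $1$ of a Brownian motion with an adapted drift. Monotonicity makes the drift positive semidefinite, so that its trace norm is its trace. This trace is a martingale, and its mean is
$$
\E\tr W=\E\tr J-\E\,\frac{\langle x_*,Jx_*\rangle}{|x_*|^2}={\rm O}(1).
$$
During a final time interval of length $t$, the drift thus moves the eigenvalues by ${\rm O}(t)$ \emph{in total}. On the other hand, Dyson Brownian motion reaches local equilibrium in time $t=N^{-1+\e}$. The general scheme, a local law followed by relaxation and comparison, is that of Erd\H{o}s, Schlein and Yau \cite{ESY}, and for the relaxation we use the theorem of Landon, Sosoe and Yau \cite{LSY}. What is new is the way a Gaussian component is extracted from a matrix selected by optimization.

\subsection{The model and results.}
Fix $C_0\geq1$. Constants $c,C>0$ depend only on $C_0$ and on the small parameters $\kappa,\e,\delta,\sigma$, and $N$ is large in terms of these. All estimates are uniform in the data $\cM,V,\beta$ below.

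\begin{definition}[Mean-field glass]\label{d:model}
Let $N\leq d\leq C_0N$, and let $\cM\subset\R^d$ be a closed set which is a smooth $N$-dimensional submanifold without boundary. Let $V:\cM\to\R$ be smooth, with $V(x)/|x|^2\to\infty$ at infinity if $\cM$ is unbounded. Let $J$ be a $d\times d$ symmetric matrix whose entries $J_{ij}$, $i\leq j$, are independent centered Gaussians of variance $(1+\delta_{ij})/N$. Set
$$
F(x)=V(x)+\tfrac12\langle x,Jx\rangle,\qquad x\in\cM .
$$
For $\beta=\infty$, $x_*$ is the global minimizer of $F$. For $0<\beta<\infty$ we assume that $\mathcal Z(J)=\int_\cM e^{-\beta F}$ is finite for all $J$, and $x_*$ is a sample of the Gibbs measure $e^{-\beta F}/\mathcal Z(J)$. In both cases $H$ is the Riemannian Hessian of $F$ at $x_*$.
\end{definition}

The minimizer is almost surely unique up to its sign, which is fixed in Subsection \ref{s:cond}. Let $P$ be the orthogonal projection onto the tangent space at $x_*$ and ${\rm II}$ the second fundamental form at this point. As operators on the tangent space,
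\begin{equation}\label{e:HA}
H=A+PJP,\qquad \langle v,Av\rangle=\nabla^2V(x_*)(v,v)+\langle {\rm II}(v,v),Jx_*\rangle .
\end{equation}
Both $P$ and $A$ are measurable with respect to
$$
\cF=\sigma(x_*,Jx_*).
$$
The function $V$ may also be random and independent of $J$. One then adds $V$ to $\cF$, and the proofs are unchanged.

For $\cM=\R^N$ and $V(x)=\sum v_i(x_i)$ we obtain \eqref{e:soft}, with arbitrary on-site potentials. For $\cM$ a sphere in $\R^{N+1}$, and $V$ the sum of an external field and of $p$-spin interactions with $p\geq3$, we obtain up to scaling every mixed spherical model with a two-spin term.

For an $N\times N$ symmetric matrix $K$ we write $m_K(z)=N^{-1}\tr(K-z)^{-1}$. For $\im z>0$, let $m(z)$ be the unique solution of
$$
m(z)=m_A\big(z+m(z)\big),\qquad \im m(z)>0 .
$$
It extends continuously to $\R$, and $\rho=\pi^{-1}\im m$ is the density of the free convolution of the spectral measure of $A$ with the semicircle law \cite{Bia}. This density is $\cF$-measurable, and the bulk is the set $\{\rho\geq\kappa\}$. If $N^{-1}\tr A^2$ is bounded, as it is with high probability for $v(x)=(x^2-1)^2$, the bulk carries all the mass of $\rho$ up to an error which vanishes with $\kappa$.

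Let $\lambda_1\leq\dots\leq\lambda_N$ be the eigenvalues of $H$ and $\psi_1,\dots,\psi_N\in\R^d$ corresponding orthonormal eigenvectors.

\begin{theorem}[Delocalization]\label{t:deloc}
For any $\kappa,\e>0$ there is $c>0$ such that, with probability at least $1-N^{-c}$,
$$
\#\big\{k:\ \rho(\lambda_k)\geq\kappa,\ \|\psi_k\|_\infty^2>N^{-1+\e}\big\}\leq N^{1-c}.
$$
\end{theorem}

The eigenvalues follow $\rho$ on all scales above their spacing, with the same precision as for a Wigner matrix.

\begin{theorem}[Local law]\label{t:ll}
For any $\kappa,\e>0$, with probability at least $1-CN^{-\e/3}$,
$$
|m_H(z)-m(z)|\leq\frac{N^\e}{N\im z}\qquad\text{for all $z$ with }\im m(z)\geq\kappa,\ \im z\geq N^{-1+\e}.
$$
\end{theorem}

Let ${\rm Sine}_1$ be the bulk limit of the GOE, normalized to have intensity one. For smooth, compactly supported $\varphi\geq0$, define
$$
\Xi_E(\varphi)=\sum_k\varphi\big(N\rho(E)(\lambda_k-E)\big),\qquad
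\mathcal L(\varphi)=\E\exp\Big(-\sum_{y\in{\rm Sine}_1}\varphi(y)\Big).
$$
Convergence of these Laplace functionals is equivalent to convergence in law of the point processes.

\begin{theorem}[Universality]\label{t:univ}
For any $\e>0$ there is a deterministic set $\mathcal E_N\subset\R$, depending on the model, with Lebesgue measure at most $N^{-1+\e}$, such that for any $\kappa>0$ and any $\varphi$ as above
$$
\lim_{N\to\infty}\ \sup_{E\notin\mathcal E_N}\ \E\Big[\one_{\rho(E)\geq\kappa}\,\Big|\E\big[e^{-\Xi_E(\varphi)}\,\big|\,\cF\big]-\mathcal L(\varphi)\Big|\Big]=0 .
$$
\end{theorem}

In particular, universality holds without exception after averaging $E$ over any interval of length $N^{-1+2\e}$.

The three theorems follow from a dynamical version of the next statement. Let $\Pi$ be the orthogonal projection onto $x_*^\perp$, with $\Pi={\rm Id}$ if $x_*=0$. We write $X\succeq Y$ if $X-Y$ is positive semidefinite.

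\begin{theorem}[Decoupling]\label{t:dec}
On an extension of the probability space there is a copy $\widetilde J$ of $J$, independent of $\cF$, such that
$$
\Pi(J-\widetilde J)\Pi\succeq0,\qquad \E\tr\big(\Pi(J-\widetilde J)\Pi\big)\leq\E\|J\|\leq C .
$$
\end{theorem}

\begin{remark}
We do not know whether the exceptional energies and eigenvectors can be removed. The spectral edges, local minima other than the global one, and couplings with no Gaussian component are not treated here. Neither are isotropic vector spins, for which $J$ would be replaced by $J\otimes{\rm Id}$.
\end{remark}

\subsection{Organization of the paper.}
Section \ref{s:dec} contains everything that is specific to glasses. It proves the monotonicity, constructs the drift and deduces Theorem \ref{t:dec}. Section \ref{s:ll} establishes a local law for Dyson Brownian motion with a drift of bounded trace, which gives Theorem \ref{t:ll}. In Section \ref{s:univ} we switch off the drift for a time slightly larger than $N^{-1}$ and obtain Theorem \ref{t:univ}. In Section \ref{s:deloc} we switch it off for a time slightly smaller than $1$ and obtain Theorem \ref{t:deloc}.

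\section{Decoupling the disorder from the configuration}\label{s:dec}

\subsection{The conditional law.}\label{s:cond}
The function $J\mapsto\min F$ is finite and concave, and $\frac12xx^{\top}$ is a supergradient for every minimizer $x$. At its points of differentiability, hence almost surely, the minimizer is therefore unique up to its sign. Remove from $\cM$ every point $x$ such that $-x\in\cM$, $V(-x)=V(x)$ and the first nonzero coordinate of $x$ is negative. The remaining Borel set $\Omega$ almost surely contains exactly one minimizer, and this is $x_*$ when $\beta=\infty$.

Fix $x\in\R^d$, and let $\Pi_x$ be the projection onto $x^\perp$. The matrix $\Pi_xJ\Pi_x$ is independent of $Jx$, and $J-\Pi_xJ\Pi_x$ is a function of $x$ and $Jx$. Let $\gamma_x$ be the law of $\Pi_xJ\Pi_x$. It is the centered Gaussian measure on symmetric operators of $x^\perp$ with covariance $\frac2N{\rm Id}$ for the Hilbert--Schmidt inner product. Set $W=\Pi J\Pi$.

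\begin{lemma}[Monotonicity]\label{l:mono}
Conditionally on $\cF$, the matrix $W$ has a density $f$ with respect to $\gamma_{x_*}$, of at most exponential growth, such that
$$
W'\succeq W''\quad\Longrightarrow\quad f(W')\geq f(W'').
$$
\end{lemma}

\begin{proof}
Keep $x$ and $Jx$ fixed, and add to $J$ an operator $Y\succeq0$ with $Yx=0$. Then $F(x')$ increases by $\frac12\langle x',Yx'\rangle\geq0$ for every $x'$, and $F(x)$ does not change.

If $\beta<\infty$, the pair $(x_*,J)$ has density $e^{-\beta F(x)}/\mathcal Z(J)$ with respect to the product of the volume measure and the law of $J$. Hence $f$ is proportional to $1/\mathcal Z(J)$, which is nondecreasing. Restricting the integral $\mathcal Z$ to a bounded set gives the growth bound.

Let $\beta=\infty$. For $x\neq0$ the gradient $\nabla F(x)$ is a nondegenerate Gaussian vector of the tangent space. Denote by $p(x)$ its density at $0$ and by $H(x,J)$ the Hessian at $x$. For measurable $\Theta\geq0$, the Kac--Rice formula \cite{AW} gives
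$$
\E\big[\Theta(x_*,J)\one_{x_*\neq0}\big]=\int_{\Omega\setminus\{0\}}p(x)\,\E\Big[\Theta(x,J)\,\one_{F(x)=\min F}\,|\det H(x,J)|\ \Big|\ \nabla F(x)=0\Big]\,\rd x .
$$
This version with a measurable weight is the coarea formula for the two projections of the manifold $\{(x,J):x\neq0,\ \nabla F(x)=0\}$. Degenerate critical points do not contribute, by Sard's theorem.

The conditioning on the right involves $Jx$ only. Hence, given $x_*=x$ and $Jx_*$, the density $f$ is proportional to
$$
\one_{F(x)=\min F}\,|\det H(x,J)| ,
$$
which has polynomial growth. If $x$ is a minimizer, it remains one after adding $Y$. Moreover $H(x,J)\succeq0$ in this case, and by \eqref{e:HA} it increases by $PYP\succeq0$. Its determinant therefore does not decrease.

Finally, on the event $x_*=0$ the density $f$ is proportional to $\one_{F(0)=\min F}$, which is again nondecreasing.
\end{proof}

\subsection{The drift.}
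By a matrix Brownian motion on a subspace of $\R^d$ we mean a Brownian motion in the symmetric operators of this subspace, with covariance $\frac{2s}N{\rm Id}$ at time $s$. In dimension $N$ its value at time $1$ is a GOE matrix, normalized to have limiting spectrum $[-2,2]$.

\begin{proposition}\label{p:drift}
On an extension of the probability space there is a filtration $(\cG_s)_{0\leq s\leq1}$ with $\cG_0=\cF$, and there are adapted processes $B,b,u$ with the following properties.
\begin{enumerate}[(i)]
\item $B+b$ is a $(\cG_s)$-matrix Brownian motion on $\R^d$, with $B=\Pi(B+b)\Pi$. Given $\cF$, the process $b$ is independent of $(B,u)$.
\item $u_s=\Pi u_s\Pi\succeq0$ for $s<1$, and $W=B_1+L_1$, where $L_s=\int_0^su_r\,\rd r$.
\item $(\tr u_s)_{s<1}$ is a continuous martingale with mean at most $\E\|J\|\leq C$. In particular, for any $\Lambda>0$,
\begin{equation}\label{e:doob}
\P\Big(\sup_{s<1}\tr u_s>\Lambda\Big)\leq C/\Lambda .
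\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
We work conditionally on $\cF$. Let $X_s$ be the sum of $sW$ and an independent matrix Brownian bridge on $x_*^\perp$. The law of $X$ has density $f(X_1)$ with respect to Wiener measure. For $s<1$ the function
$$
h(s,X)=\int f\big(X+\sqrt{1-s}\,Y\big)\,\gamma_{x_*}(\rd Y)
$$
is positive and smooth, and $h(s,X_s)$ is the density of the law of $(X_r)_{r\leq s}$. By Girsanov's theorem,
$$
B_s=X_s-\int_0^su_r\,\rd r,\qquad\text{where}\quad u_s=\frac2N\,\frac{\nabla h(s,X_s)}{h(s,X_s)},
$$
is a matrix Brownian motion on $x_*^\perp$ for $s<1$. By Lemma \ref{l:mono}, $h(s,\cdot)$ is nondecreasing. Thus $\tr(Y\nabla h)\geq0$ for all $Y\succeq0$, which means that $u_s\succeq0$.

Under Wiener measure $\nabla h(s,X_s)$ is a martingale, because the gradient commutes with the heat semigroup. Hence $u$ is a martingale under the law of $X$. Differentiating the Gaussian density gives
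$$
u_0=\int Yf(Y)\,\gamma_{x_*}(\rd Y)=\E[W\mid\cF].
$$
We now remove the conditioning. Since $\E\tr J=0$,
$$
\E\tr u_0=\E\tr W=-\E\Big[\one_{x_*\neq0}\frac{\langle x_*,Jx_*\rangle}{|x_*|^2}\Big]\leq\E\|J\|\leq C .
$$
Doob's inequality gives \eqref{e:doob}. In particular $L$ and $B$ extend continuously to $s=1$, and $W=X_1=B_1+L_1$.

Finally, take an independent matrix Brownian motion $B'$ on $\R^d$. Set $b=B'-\Pi B'\Pi$, and let $\cG_s$ be generated by $\cF$ and $(X_r,b_r)_{r\leq s}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:dec}]
Take $\widetilde J=B_1+b_1$. Then $\Pi(J-\widetilde J)\Pi=L_1\succeq0$ and $\E\tr L_1=\E\tr u_0$.
\end{proof}

\subsection{Decomposition of the Hessian.}\label{s:decomp}
We identify the tangent space with $\R^N$ through an $\cF$-measurable orthonormal basis. Then $Z_s=P(B_s+b_s)P$ is a $(\cG_s)$-matrix Brownian motion on $\R^N$. Define
\begin{equation}\label{e:K}
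K_s=A+Z_s+PL_sP .
\end{equation}
Let $\hat x=x_*/|x_*|$, with $\hat x=0$ if $x_*=0$. The matrices $J-W$ and $b_s$ are of the form $\hat xy^\top+y\hat x^\top$. Hence $H-K_1=P(J-W-b_1)P$ has rank at most two.

For $0<t\leq1/2$ we introduce
\begin{align*}
S&=A+P(J-W)P+P(B_{1-t}+L_{1-t})P,\\
H^\flat&=S+P(B_1-B_{1-t})P,\\
H^\sharp&=S+Z_1-Z_{1-t}.
\end{align*}
The matrix $S$ is $\cG_{1-t}$-measurable, and $S-K_{1-t}$ has rank at most two. Given $\cG_{1-t}$, the difference $H^\sharp-S$ is $\sqrt t$ times a GOE matrix. Moreover
\begin{equation}\label{e:dec}
H=H^\flat+D,\qquad H^\sharp=H^\flat+\sqrt t\,(wg^\top+gw^\top).
\end{equation}
Here $D=P(L_1-L_{1-t})P$ and $w=P\hat x$, so that
\begin{equation}\label{e:D}
D\succeq0,\qquad \E\tr D\leq Ct,\qquad |w|\leq1 .
\end{equation}
The vector $g$ is $Py$, where $b_1-b_{1-t}=\sqrt t(\hat xy^\top+y\hat x^\top)$. Given $\cF$, it is centered Gaussian with covariance $N^{-1}({\rm Id}-\frac12ww^\top)$ and independent of $H^\flat$. If $x_*=0$ we take $g=0$.

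\section{Analysis of the flow}\label{s:ll}

We will often use the following consequence of interlacing:
\begin{equation}\label{e:rank}
|m_K(z)-m_{K'}(z)|\leq\frac{\pi\,{\rm rank}(K-K')}{N\im z}.
\end{equation}

\subsection{A priori estimates.}
For $T\in[1/2,1]$ and $\im z>0$, let $m_T(z)$ be the unique solution of $m_T=m_A(z+Tm_T)$ in the upper half plane. Thus $m_1=m$.

\begin{lemma}\label{l:free}
We have $|m_T|\leq T^{-1/2}$. Let $c_\kappa=\kappa^3/4$, and assume that $\rho(E)\geq\kappa$, $|z-E|\leq c_\kappa$ and $1-T\leq c_\kappa$. Then
$$
|m_T(z)-m(E)|\leq2\kappa^{-2}\big(|z-E|+1-T\big)\leq\kappa,\qquad \im m_T(z)\geq2\kappa .
$$
\end{lemma}

\begin{proof}
The computation is standard, see \cite{Bia}. Let $\nu$ be the spectral measure of $A$ and $\omega=z+Tm_T(z)$. Then
$$
\int\frac{\nu(\rd a)}{|a-\omega|^2}=\frac{\im m_T}{\im\omega}\leq\frac1T .
$$
This gives $|m_T|^2\leq1/T$ and $|m_A'(\omega)|\leq1/T$. Together with Jensen's inequality, it also gives
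$$
\re\big(1-Tm_A'(\omega)\big)\geq T\int\Big(\frac1{|a-\omega|^2}-\re\frac1{(a-\omega)^2}\Big)\nu(\rd a)
=2T\int\frac{(\im\omega)^2}{|a-\omega|^4}\,\nu(\rd a)\geq2T(\im m_T)^2 .
$$
Since $m_T'=m_A'(\omega)/(1-Tm_A'(\omega))$, we obtain $|m_T'|\leq2(\im m_T)^{-2}$.

By uniqueness, $m_T(z')=m(E)$ at the point $z'=E+(1-T)m(E)$, and $\im m(E)\geq\pi\kappa$. Along the segment from $z'$ to $z$ we have $|m_T'|\leq2\kappa^{-2}$ as long as $\im m_T\geq\kappa$. The segment has length at most $|z-E|+1-T\leq2c_\kappa$, so this holds on all of it, and the lemma follows.
\end{proof}

\subsection{Local law in the presence of a drift.}
The next proof uses the method of characteristics, as in \cite{HL,vSW}. The point is that the drift enters only through its trace norm.

\begin{proposition}\label{p:ll}
Let $\kappa,\sigma>0$ and $T\in[1/2,1]$. Let $K_s=A+Z_s+\int_0^sv_r\,\rd r$, where $A$ is deterministic, $Z$ is a matrix Brownian motion on $\R^N$ and $v\succeq0$ is progressively measurable. Outside an event of probability $e^{-N^\sigma}$, the bound $\sup_{s<T}\tr v_s\leq N^\sigma$ implies
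$$
|m_{K_T}(z)-m_T(z)|\leq\frac{N^{2\sigma}}{N\im z}\qquad\text{for all $z$ with }\im m_T(z)\geq\kappa,\ \im z\geq N^{-1+3\sigma}.
$$
\end{proposition}

\begin{proof}
Replacing $v_s$ by $v_s\one_{\tr v_s\leq N^\sigma}$, we may assume that the bound on $v$ always holds. Fix $z$ as in the statement, and set
$$
\mu=m_T(z),\qquad z_s=z+(T-s)\mu,\qquad \eta_s=\im z_s,\qquad G_s=(K_s-z_s)^{-1},\qquad Y_s=\tfrac1N\tr G_s-\mu .
$$
Then $Y_0=0$ and $\rd\eta_s=-\im\mu\,\rd s$. It\^o's formula gives
\begin{equation}\label{e:ito}
\rd Y_s=-\frac1N\tr(G_s^2\,\rd Z_s)+Y_s\,\frac{\tr G_s^2}N\,\rd s+\Big(\frac{\tr G_s^3}{N^2}-\frac{\tr(G_s^2v_s)}N\Big)\rd s .
\end{equation}
Let $\tau$ be the first time at which $|Y_s|=N^{2\sigma}/(2N\eta_s)$, or $\tau=T$ if there is none. For $s\leq\tau$ we have $|Y_s|\leq N^{-\sigma}\leq\im\mu$, and so
\begin{equation}\label{e:ward}
\frac1N\tr|G_s|^2\leq\alpha_s:=\frac{\im\mu+|Y_s|}{\eta_s}\leq\frac{2\im\mu}{\eta_s}.
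\end{equation}
The last term of \eqref{e:ito} is thus at most $(2\im\mu+N^\sigma)/(N\eta_s^2)$. Its integral up to time $s\leq\tau$ is at most $CN^\sigma/(N\eta_s)$.

The real and imaginary parts of the martingale term, stopped at $\tau$, have quadratic variation at time $s$ at most
$$
\int_0^{s\wedge\tau}\frac2{N^3}\tr|G_r|^4\,\rd r\leq\int_0^s\frac{4\im\mu}{N^2\eta_r^3}\,\rd r\leq\frac2{(N\eta_s)^2}.
$$
We apply the exponential maximal inequality at the ${\rm O}(\log N)$ times at which $\eta_s/\im z$ is a power of two. Outside an event of probability $e^{-cN^{2\sigma}}$, the martingale is then bounded by $2N^\sigma/(N\eta_s)$ for all $s\leq\tau$. In that case
$$
|Y_s|\leq\frac{CN^\sigma}{N\eta_s}+\int_0^s\alpha_r|Y_r|\,\rd r,\qquad s\leq\tau .
$$
By definition of $\tau$ we have $\int_0^\tau|Y_r|\eta_r^{-1}\rd r\leq N^{-\sigma}/\kappa$. Hence $\exp(\int_r^s\alpha)\leq2\eta_r/\eta_s$ for $r\leq s\leq\tau$. Gr\"onwall's lemma and \eqref{e:ward} yield
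$$
|Y_s|\leq\frac{CN^\sigma}{N\eta_s}\Big(1+2\int_0^s\alpha_r\,\rd r\Big)\leq\frac{CN^\sigma\log N}{N\eta_s}.
$$
This is strictly below the threshold defining $\tau$. Therefore $\tau=T$ and $|Y_T|\leq N^{2\sigma}/(2N\im z)$.

It remains to make the bound uniform in $z$. If $\im m_T(z)\geq\kappa$, then $z+Tm_T(z)$ is within distance $1/\kappa$ of an eigenvalue of $A$. The domain in the statement is thus covered by $N$ discs of bounded radius, and it has an $N^{-5}$-net of polynomial size. A union bound concludes the proof, since $m_{K_T}$ and $m_T$ are $N^2$-Lipschitz on $\{\im z\geq N^{-1}\}$.
\end{proof}

\subsection{Proof of Theorem \ref{t:ll}.}
The theorem is the case $K=H$, $\sigma=\e/3$ of the following statement.

\begin{corollary}\label{c:ll}
Let $\kappa,\sigma>0$ and $0<t\leq1/2$. With probability at least $1-CN^{-\sigma}$, each of the pairs $(K,T)=(H,1)$, $(H^\sharp,1)$, $(S,1-t)$ satisfies
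$$
|m_K(z)-m_T(z)|\leq\frac{2N^{2\sigma}}{N\im z}\qquad\text{for all $z$ with }\im m_T(z)\geq\kappa,\ \im z\geq N^{-1+3\sigma}.
$$
\end{corollary}

\begin{proof}
Condition on $\cF$. Apply Proposition \ref{p:ll} to the process \eqref{e:K} at times $1$ and $1-t$, and at time $1$ to the process with drift $Pu_sP\,\one_{s\leq1-t}$. The three resulting matrices differ from $H$, $S$ and $H^\sharp$ by matrices of rank at most two. We conclude with \eqref{e:doob} and \eqref{e:rank}.
\end{proof}

\section{Eigenvalue statistics}\label{s:univ}

We may assume $\e<1/2$. In this section
\begin{equation}\label{e:par}
\delta=\e/10,\qquad \eta=N^{-1+\delta},\qquad t=N^{-1+5\delta},\qquad a=N^{2\delta}.
\end{equation}
We denote by $n(K,e)$ the number of eigenvalues of $K$ in $(-\infty,e]$. It is nonincreasing in $K$.

\subsection{Relaxation.}
The following is a special case of \cite[Theorem 2.2]{LSY}.

\begin{theorem}[Landon, Sosoe and Yau]\label{t:lsy}
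Let $S$ be a deterministic $N\times N$ symmetric matrix with $\|S\|\leq N^C$, such that
$$
c\leq\im m_S(z)\leq C\qquad\text{for }|\re z|\leq N^{-\delta},\ N^{-1+\delta}\leq\im z\leq10 .
$$
Let $Z$ be a GOE matrix and $N^{-1+2\delta}\leq t\leq N^{-3\delta}$. Let $\hat\rho$ be the density whose Stieltjes transform solves $\hat m(z)=m_S(z+t\hat m(z))$. Then the correlation functions of the eigenvalues of $N\hat\rho(0)(S+\sqrt tZ)$, tested against smooth compactly supported functions, converge to those of ${\rm Sine}_1$.
\end{theorem}

Since ${\rm Sine}_1$ is determined by its correlation functions, the point processes converge in law. We need a version with no bound on the norm.

\begin{lemma}\label{l:relax}
Let $S$, $E\in\R$ and $\mu\in\mathbb C$ be deterministic, possibly depending on $N$, with $|\mu|\leq1$ and $\im\mu\geq\kappa$. Assume that
\begin{equation}\label{e:reg}
|m_S(z)-\mu|\leq C\big(|z-E|+N^{-\delta/3}\big)\qquad\text{for }|z-E|\leq c,\ \im z\geq\eta .
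\end{equation}
Then the eigenvalues of $\pi^{-1}N\im\mu\,(S+\sqrt tZ-E)$ converge in law to ${\rm Sine}_1$.
\end{lemma}

\begin{proof}
By translation we take $E=0$. Let $S'$ be obtained from $S$ by moving each eigenvalue outside $[-N^{10},N^{10}]$ to the nearest endpoint. Then $S'$ also satisfies \eqref{e:reg}.

Write $K=S+\sqrt tZ$ and $K'=S'+\sqrt tZ$ in block form, the second block corresponding to the eigenvalues that were moved. With probability tending to one, $\|\sqrt tZ\|\leq1$. For $|e|\leq1$ the second diagonal blocks of $K-e$ and $K'-e$ then have the same signature, which does not depend on $e$. Their Schur complements are both within $2N^{-10}$ of the common first block. Additivity of the signature gives
$$
n(K',e-4N^{-10})\leq n(K,e)\leq n(K',e+4N^{-10}),\qquad |e|\leq1/2 .
$$
It therefore suffices to treat $S'$, and we assume $\|S\|\leq N^{10}$.

For $\im z$ below a small constant, the bounds on $\im m_S$ in Theorem \ref{t:lsy} follow from \eqref{e:reg}. They extend to $\im z\leq10$, because $y\mapsto y\im m_S(x+\ii y)$ is nondecreasing and at most $1$.

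It remains to identify $\hat\rho(0)$. Let $0<y\leq t$. By \eqref{e:reg}, the map $\zeta\mapsto m_S(\ii y+t\zeta)$ sends the disc $|\zeta-\mu|\leq\kappa/2$ into the concentric disc of radius $CN^{-\delta/3}$. It has a fixed point there, which must be $\hat m(\ii y)$. Letting $y\to0$ gives $\pi\hat\rho(0)=\im\mu+{\rm O}(N^{-\delta/3})$.
\end{proof}

\subsection{Comparison of counting functions.}
The rank two term in \eqref{e:dec} has trace norm of order $\sqrt t$, which is much larger than $t$. To control it locally we use the independence of $g$, through the classical formula for the spectral shift function.

\begin{lemma}\label{l:shift}
For any symmetric $K$, any $g\in\R^N$, $\theta\in\R$ and $z=E+\ii\eta$,
$$
\int_{E-\eta}^{E+\eta}\big|n(K+\theta gg^\top,e)-n(K,e)\big|\,\rd e\leq2\pi\eta\,|\theta|\,\big|\langle g,(K-z)^{-1}g\rangle\big| .
$$
\end{lemma}

\begin{proof}
Denote the integrand by $\xi(e)$. It has compact support and values in $\{0,1\}$, and
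$$
1+\theta\langle g,(K-z)^{-1}g\rangle=\frac{\det(K+\theta gg^\top-z)}{\det(K-z)}=\exp\Big({\rm sgn}(\theta)\int_\R\frac{\xi(e)}{e-z}\,\rd e\Big).
$$
The imaginary part of the last integral lies in $[0,\pi)$, and it is at least $(2\eta)^{-1}\int_{E-\eta}^{E+\eta}\xi$. The lemma follows from the inequality $|\arg(1+\zeta)|\leq\pi|\zeta|$.
\end{proof}

\subsection{Proof of Theorem \ref{t:univ}.}
We use the matrices of Subsection \ref{s:decomp} with the parameters \eqref{e:par}. Define $\Xi^\sharp_E(\varphi)$ in the same way as $\Xi_E(\varphi)$, with $H^\sharp$ in place of $H$. Constants may now depend on $\varphi$.

\medskip\noindent{\it First step: universality for $H^\sharp$.}
Apply Corollary \ref{c:ll} with $\sigma=\delta/3$, and Lemma \ref{l:free}. Outside an event of probability $CN^{-\delta/3}$, the inequality $\rho(E)\geq\kappa$ implies \eqref{e:reg} with $\mu=m(E)$. The validity of \eqref{e:reg} is $\cG_{1-t}$-measurable. Lemma \ref{l:relax} holds along any sequence satisfying its assumptions, so its conclusion is uniform. Applying it conditionally on $\cG_{1-t}$, we obtain
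\begin{equation}\label{e:sharp}
\sup_{E\in\R}\ \E\Big[\one_{\rho(E)\geq\kappa}\,\Big|\E\big[e^{-\Xi^\sharp_E(\varphi)}\,\big|\,\cF\big]-\mathcal L(\varphi)\Big|\Big]\to0 .
\end{equation}

\medskip\noindent{\it Second step: the exceptional set.}
Let $H_\pm=H^\flat\pm at\,ww^\top$. Since
$$
\pm\sqrt t\,(wg^\top+gw^\top)\preceq at\,ww^\top+a^{-1}gg^\top,
$$
both $H^\flat$ and $H^\sharp$ lie between $H_--a^{-1}gg^\top$ and $H_++a^{-1}gg^\top$. Consequently
\begin{equation}\label{e:xi}
|n(H,e)-n(H^\sharp,e)|\leq\xi_0(e)+\xi_+(e)+\xi_-(e),
\end{equation}
where
\begin{align*}
\xi_0(e)&=\big(n(H^\flat,e)-n(H,e)\big)+\big(n(H_-,e)-n(H_+,e)\big),\\
\xi_\pm(e)&=\big|n(H_\pm\pm a^{-1}gg^\top,e)-n(H_\pm,e)\big| .
\end{align*}
Both differences in $\xi_0$ are nonnegative, and $\int\xi_0=\tr D+2at|w|^2$. Define
$$
q(E)=N\int_{E-\eta}^{E+\eta}\E\,\xi_0(e)\,\rd e,\qquad \mathcal E_N=\{E:q(E)>N^{-\delta}\}.
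$$
By \eqref{e:D}, $\int q\leq CN\eta\,at=CN^{-1+8\delta}$. Hence $\mathcal E_N$ has measure at most $CN^{-1+9\delta}\leq N^{-1+\e}$. It does not depend on $\kappa$ or $\varphi$.

\medskip\noindent{\it Third step: the rank one terms.}
Fix $E$, and let $z=E+\ii\eta$ and $G_\pm=(H_\pm-z)^{-1}$. The matrices $H_\pm-H^\sharp$ have rank at most two. By Lemma \ref{l:free}, Corollary \ref{c:ll} and \eqref{e:rank}, the inequality $\rho(E)\geq\kappa$ implies $|m_{H_\pm}(z)|\leq2$, outside an event of probability $CN^{-\delta/3}$.

Given $\cF$, the vector $g$ is independent of $H_\pm$. Let $\Sigma$ be its covariance. When $|m_{H_\pm}(z)|\leq2$, Wick's formula gives
$$
\E_g|\langle g,G_\pm g\rangle|^2=|\tr\Sigma G_\pm|^2+2\tr(\Sigma G_\pm\Sigma G_\pm^*)\leq\Big(2+\frac1{N\eta}\Big)^2+\frac4{N\eta}\leq C .
$$
On the same event, Lemma \ref{l:shift} then yields
\begin{equation}\label{e:xipm}
\E_g\Big[N\int_{E-\eta}^{E+\eta}\xi_\pm(e)\,\rd e\Big]\leq\frac{CN\eta}a=CN^{-\delta}.
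\end{equation}

\medskip\noindent{\it Conclusion.}
Assume $\rho(E)\geq\kappa$, and recall that $\rho\leq1/\pi$. The function $e\mapsto\varphi(N\rho(E)(e-E))$ is supported in $[E-\eta,E+\eta]$, and its derivative is bounded by $CN$. Integration by parts gives
$$
|\Xi_E(\varphi)-\Xi_E^\sharp(\varphi)|\leq CN\int_{E-\eta}^{E+\eta}|n(H,e)-n(H^\sharp,e)|\,\rd e .
$$
For $E\notin\mathcal E_N$, equations \eqref{e:xi} and \eqref{e:xipm} therefore imply
$$
\E\Big[\one_{\rho(E)\geq\kappa}\,\big|e^{-\Xi_E(\varphi)}-e^{-\Xi^\sharp_E(\varphi)}\big|\Big]\leq CN^{-\delta/3}.
$$
Together with \eqref{e:sharp}, this proves the theorem.\qed

\section{Eigenvectors}\label{s:deloc}

\subsection{Resolvent entries after adding a Gaussian component.}
The following estimate holds for an arbitrary initial matrix. Bounds with this uniformity appear in \cite{APSSS}.

\begin{lemma}\label{l:schur}
Let $K=S+\sqrt tZ$, with $S$ deterministic and $Z$ a GOE matrix. For any unit vector $q$ and any $z$ with $y=\im z\geq2\pi/(\kappa N)$,
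$$
\P\Big(\im m_K(z)\geq\kappa,\ \big|\langle q,(K-z)^{-1}q\rangle\big|>\frac8{\kappa t}\Big)\leq e^{-\kappa Ny/16}.
$$
\end{lemma}

\begin{proof}
By orthogonal invariance we take $q=e_1$. Let $K^{(1)}$ be the minor obtained by removing the first row and column, and $\Gamma=\im(K^{(1)}-z)^{-1}$. Let $h$ be the first column of $K$ without its first entry. The Schur complement formula gives
$$
|(K-z)^{-1}_{11}|^{-1}\geq\langle h,\Gamma h\rangle .
$$
By interlacing, $\im m_K(z)\geq\kappa$ implies $\tr\Gamma\geq\kappa N-\pi/y\geq\kappa N/2$.

Given $K^{(1)}$, the vector $h$ is Gaussian with covariance $\frac tN{\rm Id}$. Whatever its mean, since $0\preceq y\Gamma\preceq{\rm Id}$,
$$
\E_h\exp\Big(-\frac{Ny}{2t}\langle h,\Gamma h\rangle\Big)\leq\det({\rm Id}+y\Gamma)^{-1/2}\leq e^{-y\tr\Gamma/4}.
$$
By Markov's inequality, the event $\langle h,\Gamma h\rangle\leq t\tr\Gamma/(4N)$ has conditional probability at most $e^{-y\tr\Gamma/8}$. The lemma follows.
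\end{proof}

\subsection{Proof of Theorem \ref{t:deloc}.}
We may assume $\e<1$. We now use Subsection \ref{s:decomp} with
$$
\delta=\e/6,\qquad \eta=N^{-1+\delta},\qquad t=N^{-4\delta}.
$$
Let $R=H-H^\sharp$. By \eqref{e:dec} and \eqref{e:D}, $\E\tr|R|\leq C\sqrt t$. Set $q_i=Pe_i$ for $1\leq i\leq d$, so that $|q_i|\leq1$ and $\psi_k(i)=\langle q_i,\psi_k\rangle$. Consider the $\cF$-measurable domain
$$
\mathcal D=\{z:\ \im m(z)\geq2\kappa,\ \im z\geq\eta\}.
$$
With probability at least $1-CN^{-\delta/3}$ we have $\tr|R|\leq N^{-\delta}$ and, for all $z\in\mathcal D$ and all $i$,
\begin{equation}\label{e:good}
|m_H(z)|\leq2,\qquad \im m_{H^\sharp}(z)\geq\kappa,\qquad \big|\langle q_i,(H^\sharp-z)^{-1}q_i\rangle\big|\leq C/t .
\end{equation}
The first two bounds come from Corollary \ref{c:ll} with $\sigma=\delta/3$. The third one is Lemma \ref{l:schur}, applied conditionally on $\cG_{1-t}$ on an $N^{-5}$-net of $\mathcal D$. The rest of the proof is deterministic and takes place on this event. By Lemma \ref{l:free}, if $\rho(E)\geq\kappa$ then $E+\ii y\in\mathcal D$ for $\eta\leq y\leq c_\kappa$.

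Define
$$
Q(E)=|H^\sharp-E-\ii\eta|^{-1},\qquad r(E)=\tr\big(|R|\,Q(E)\big).
$$
We call an index $k$ with $\rho(\lambda_k)\geq\kappa$ \emph{good} if $r(\lambda_k)\leq1/2$, and \emph{bad} otherwise.

\medskip\noindent{\it There are few bad indices.}
In terms of the eigenvalues $\lambda_j^\sharp$ of $H^\sharp$,
$$
r(E)=\sum_j\frac{r_j}{|\lambda_j^\sharp-E-\ii\eta|},\qquad r_j\geq0,\qquad\sum_jr_j=\tr|R|\leq N^{-\delta}.
$$
The terms with $|\lambda_j^\sharp-E|>1$ contribute at most $N^{-\delta}$. The sum of the other terms has integral over $E$ at most $CN^{-\delta}\log N$. Hence the set $\{r>1/4\}$ has measure at most $CN^{-\delta}\log N$.

Divide $\R$ into intervals of length $\eta$. On each of them $r$ varies by a factor at most $2$. An interval containing $\lambda_k$ for a bad $k$ is therefore included in $\{r>1/4\}$. It contains at most $2N\eta\im m_H(\lambda_k+\ii\eta)\leq4N\eta$ eigenvalues of $H$. Thus there are at most $CN^{1-\delta}\log N$ bad indices.

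\medskip\noindent{\it Good eigenvectors are delocalized.}
Let $k$ be good, $z=\lambda_k+\ii\eta$ and $Q=Q(\lambda_k)$. The matrix $U=Q^{1/2}(H^\sharp-z)Q^{1/2}$ is unitary. Since $-|R|\preceq R\preceq|R|$, we have $\|Q^{1/2}RQ^{1/2}\|\leq r(\lambda_k)\leq1/2$. The identity
$$
(H-z)^{-1}=Q^{1/2}\big(U+Q^{1/2}RQ^{1/2}\big)^{-1}Q^{1/2}
$$
then shows that
$$
|\psi_k(i)|^2\leq\eta\im\langle q_i,(H-z)^{-1}q_i\rangle\leq2\eta\,\langle q_i,Qq_i\rangle .
$$
We split the spectrum of $H^\sharp$ dyadically according to the distance to $\lambda_k$, and use \eqref{e:good}:
$$
\langle q_i,Qq_i\rangle\leq\frac2{c_\kappa}+4\sum_{j\geq0:\ 2^j\eta\leq c_\kappa}\im\big\langle q_i,(H^\sharp-\lambda_k-\ii2^j\eta)^{-1}q_i\big\rangle\leq\frac{C\log N}t .
$$
We conclude that $\|\psi_k\|_\infty^2\leq CN^{-1+5\delta}\log N\leq N^{-1+\e}$. This proves the theorem with $c=\delta/4$.\qed

\begin{thebibliography}{99}\small

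\bibitem{APSSS} M. Aizenman, R. Peled, J. Schenker, M. Shamis, S. Sodin, \emph{Matrix regularizing effects of Gaussian perturbations}, Commun. Contemp. Math. 19 (2017).

\bibitem{AB} A. Auffinger, G. Ben Arous, \emph{Complexity of random smooth functions on the high-dimensional sphere}, Ann. Probab. 41 (2013).

\bibitem{ABC} A. Auffinger, G. Ben Arous, J. \v{C}ern\'y, \emph{Random matrices and complexity of spin glasses}, Comm. Pure Appl. Math. 66 (2013).

\bibitem{AW} J.-M. Aza\"is, M. Wschebor, \emph{Level sets and extrema of random processes and fields}, Wiley, 2009.

\bibitem{BGK} N. P. Baskerville, D. Granziol, J. P. Keating, \emph{Appearance of random matrix theory in deep learning}, Physica A 590 (2022).

\bibitem{BKMNG} N. P. Baskerville, J. P. Keating, F. Mezzadri, J. Najnudel, D. Granziol, \emph{Universal characteristics of deep neural network loss surfaces from random matrix theory}, J. Phys. A 55 (2022).

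\bibitem{BCNS} D. Belius, J. \v{C}ern\'y, S. Nakajima, M. A. Schmidt, \emph{Triviality of the geometry of mixed $p$-spin spherical Hamiltonians with external field}, J. Stat. Phys. 186 (2022).

\bibitem{Bia} P. Biane, \emph{On the free convolution with a semi-circular distribution}, Indiana Univ. Math. J. 46 (1997).

\bibitem{BLRUZ} E. Bouchbinder, E. Lerner, C. Rainone, P. Urbani, F. Zamponi, \emph{Low-frequency vibrational spectrum of mean-field disordered systems}, Phys. Rev. B 103 (2021).

\bibitem{BM} A. J. Bray, M. A. Moore, \emph{Evidence for massless modes in the `solvable model' of a spin glass}, J. Phys. C 12 (1979).

\bibitem{Eld} R. Eldan, \emph{Gaussian-width gradient complexity, reverse log-Sobolev inequalities and nonlinear large deviations}, Geom. Funct. Anal. 28 (2018).

\bibitem{ESY} L. Erd\H{o}s, B. Schlein, H.-T. Yau, \emph{Universality of random matrices and local relaxation flow}, Invent. Math. 185 (2011).

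\bibitem{Fol} H. F\"ollmer, \emph{An entropy approach to the time reversal of diffusion processes}, Lecture Notes in Control and Inform. Sci. 69, Springer, 1985.

\bibitem{Fyo} Y. V. Fyodorov, \emph{Complexity of random energy landscapes, glass transition, and absolute value of the spectral determinant of random matrices}, Phys. Rev. Lett. 92 (2004).

\bibitem{HL} J. Huang, B. Landon, \emph{Rigidity and a mesoscopic central limit theorem for Dyson Brownian motion for general $\beta$ and potentials}, Probab. Theory Related Fields 175 (2019).

\bibitem{LSY} B. Landon, P. Sosoe, H.-T. Yau, \emph{Fixed energy universality of Dyson Brownian motion}, Adv. Math. 346 (2019).

\bibitem{LSSY} J. O. Lee, K. Schnelli, B. Stetler, H.-T. Yau, \emph{Bulk universality for deformed Wigner matrices}, Ann. Probab. 44 (2016).

\bibitem{Leh} J. Lehec, \emph{Representation formula for the entropy and functional inequalities}, Ann. Inst. Henri Poincar\'e Probab. Stat. 49 (2013).

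\bibitem{SMP} S. K. Sarkar, G. S. Matharoo, A. Pandey, \emph{Universality in the vibrational spectra of single-component amorphous clusters}, Phys. Rev. Lett. 92 (2004).

\bibitem{SDF} S. Sastry, N. Deo, S. Franz, \emph{Spectral statistics of instantaneous normal modes in liquids and random matrices}, Phys. Rev. E 64 (2001).

\bibitem{Sel} M. Sellke, \emph{On marginal stability in low temperature spherical spin glasses}, preprint (2024).

\bibitem{vSW} P. von Soosten, S. Warzel, \emph{Non-ergodic delocalization in the Rosenzweig--Porter model}, Lett. Math. Phys. 109 (2019).

\bibitem{Sub17} E. Subag, \emph{The complexity of spherical $p$-spin models: a second moment approach}, Ann. Probab. 45 (2017).

\bibitem{Sub21} E. Subag, \emph{Following the ground states of full-RSB spherical spin glasses}, Comm. Pure Appl. Math. 74 (2021).

\bibitem{SZ} E. Subag, O. Zeitouni, \emph{The extremal process of critical points of the pure $p$-spin spherical spin glass model}, Probab. Theory Related Fields 168 (2017).

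\end{thebibliography}

\end{document}
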